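# Conjugacy classes of finite groups of automorphisms of ℂ³ in the Cremona group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite group of polynomial automorphisms of $\mathbb C^3$ is conjugate, in the Cremona group, to a group of linear maps. It follows that all finite quotients of $\mathbb C^3$ are rational. We also obtain the classification of all locally finite automorphisms of $\mathbb C^3$ up to birational conjugation.

## 1. Introduction

Let $X=\mathbb C^3$, let $R=\mathbb C[x,y,z]$ be its ring of functions and let $\omega=dx\wedge dy\wedge dz$. We are concerned with the three groups
$$GL(3,\mathbb C)\ \subset\ Aut(X)\ \subset\ Bir(X).$$

The *linearization problem* asks whether every reductive subgroup of the second group is conjugate to a subgroup of the first; see [Kr] for its history. The answer is positive for $\mathbb C^*$ [KKMR], and in fact for all infinite reductive groups, by a theorem of Kraft and Russell [KR]. These proofs do not apply to finite groups.

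One may also allow conjugation in the Cremona group $Bir(X)$, a point of view developed in [Po]. Blanc [Bl] classified the affine automorphisms up to birational conjugation. He found that, in dimension at least two, those of finite order are determined by their order. This is false for arbitrary birational maps: already some involutions are not conjugate to linear ones [Po].

*Our aim is to solve the birational linearization problem in dimension three, with no assumption on the group or on the degrees of its elements.* We make no claim about conjugation inside $Aut(X)$.

**Theorem 1 (Finite subgroups of $Aut(\mathbb C^3)$).** *Let $G\subset Aut(X)$ be a finite group.*

- *$G$ is conjugate in $Bir(X)$ to a subgroup of $GL(3,\mathbb C)$. With [KR], the same then holds for every reductive subgroup.*
- *The quotient $X/G$ is rational.*

An automorphism is *locally finite* if the degrees of its iterates are bounded. As in [Bl], a map $(x,y,z)\mapsto(x+1,\alpha y,\beta z)$ is called *almost-diagonal*.

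**Theorem 2 (Conjugacy classes of locally finite automorphisms).**

- *Every locally finite automorphism of $\mathbb C^3$ is conjugate in $Bir(X)$ to a diagonal or an almost-diagonal one. Its class is thus one of those described in [Bl, Theorem 1].*
- *In particular, two polynomial automorphisms of $\mathbb C^3$ of the same finite order are conjugate in $Bir(X)$.*

The main step is a structure theorem. We write LND for "non-zero locally nilpotent derivation". For a subfield $K\subset\mathbb C(X)$, we write $R_K$ for the algebra generated by $R$ and $K$.

**Theorem 3 (The three types).** *A finite group $G\subset Aut(X)$ is of at least one of the following types.*

1. *$G$ is linear in some polynomial coordinates.*
2. *$G$ preserves the kernel of an LND of $R$.*
3. *$G$ preserves a subring $\mathbb C[f]\subset R$ and, for $K=\mathbb C(f)$, a degree function on $R_K$ whose graded ring is $K[U,V,Z]/(UV-Z^d)$, with $d\ge1$ and $U,V,Z$ of positive degree.*

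The minimal model program provides an invariant divisor at infinity (Section 3). It gives type 2 or 3 (Section 4), or else an invariant toric degeneration of $X$, which we simplify by mutations (Section 5). Section 6 studies the polynomials $f$ occurring in type 3, and Section 7 proves Theorems 1 and 2.

Several tools are borrowed. Leading terms of derivations go back to Makar-Limanov (see [Fr]). The log minimal model program was applied to affine threefolds in [Ki], and the homology sphere at infinity is used in [LZ]. Our descent is modelled on the mutations of [HP] and [ACGK]. Proposition 15 is in the spirit of Sathaye's argument, as used in [KR].

## 2. Degenerations of the polynomial ring

A *degree function* $w$ is the opposite of a real valuation of $\mathbb C(X)/\mathbb C$. We denote by $\bar\varphi\in \mathrm{gr}_wR$ the leading form of $\varphi$. For $w=-\mathrm{ord}_S$, with $S$ a prime divisor on some model, we put $a(w)=-1-\mathrm{ord}_S\,\omega$, and we extend this by homogeneity. Since logarithmic forms have at most simple poles,
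$$d\varphi_1\wedge d\varphi_2\wedge d\varphi_3=J\omega\neq0\ \Longrightarrow\ a(w)+w(J)\le w(\varphi_1)+w(\varphi_2)+w(\varphi_3).\tag{1}$$

A *degeneration* of $R$ is a finitely generated ring $A=\mathrm{gr}_wR$, where $w>0$ on non-constant polynomials. It is *invariant* if $w$ is $G$-invariant.

We use a standard fact on initial ideals [KaM]. Suppose that a valuation $\nu$ of $A$ is compatible with the grading and that $\mathrm{gr}_\nu A$ is finitely generated. Then $\mathrm{gr}_\nu A$ is again a degeneration of $R$: give the weights $w-\varepsilon\nu$ to lifts of its generators. It is invariant if $w$ and $\nu$ are. In the same way, real weights can be replaced by nearby rational ones.

We call a degeneration a *cone* if it is normal with rational singularities. Take $w$ integral. The Rees algebra $\mathcal R=\bigoplus_m R_{\le m}\tau^m$ is factorial, because $\tau$ is prime and $\mathcal R[\tau^{-1}]=R[\tau^{\pm1}]$. It has rational singularities, since $A=\mathcal R/\tau$ has. So a cone is Gorenstein, and its canonical module is generated by the leading form $\bar\omega$, of degree $a(w)$.

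Away from its vertex, $C=\operatorname{Spec}A$ is singular only along finitely many *rays*, with Du Val transversal singularities.

**Lemma 1.** *Let $A$ be a cone.*

(i) *$\operatorname{Proj}A$ has Picard rank one and $\mathrm{Cl}(A)$ is finite.*

(ii) *$H_1(C_{reg},\mathbb Z)$ is the direct sum, over the singular rays, of the groups $H_1$ of the transversal links, taken modulo monodromy.*

*Proof.* (i) Let $F=\operatorname{Proj}\mathcal R=X\cup S$. We have $H^1(\mathcal O_F)=H^2(\mathcal O_F)=0$ and $\mathrm{Cl}(F)=\mathbb ZS$, so $b_2(F)=1$. As $H^2_c(X)=H^3_c(X)=0$, we get $b_2(S)=1$. The surface $S$ has rational singularities and $H^1(\mathcal O_S)=0$, which gives (i).

(ii) The variety $X$ is the Milnor fibre of the smoothing $\tau$ of $C$, so the boundary of this Milnor fibre is a homology sphere. This boundary is the union of a piece homotopy equivalent to $C_{reg}$ and, for each singular ray, of a piece $M_i$ fibred over a circle. The fibre of $M_i$ is the Milnor fibre of a Du Val point, which is simply connected. Mayer–Vietoris gives
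$$\textstyle\bigoplus H_1(\partial M_i)\cong H_1(C_{reg})\oplus\bigoplus H_1(M_i),$$
and $H_1(M_i)=\mathbb Z$ is the homology of the circle. ∎

A *toric cone* is a degeneration which is a normal semigroup algebra.

**Corollary 2.** *A toric cone has the form $\mathbb C[T_1,T_2,T_3]^\Gamma$ with $\Gamma=\mu_{d_1}\times\mu_{d_2}\times\mu_{d_3}$. Here $\mu_{d_i}$ fixes $T_i$ and acts by $(\zeta,\zeta^{-1})$ on the other variables, and the $d_i$ are pairwise coprime. If $\lambda_i=w(T_i)$, then $a(w)=\lambda_1+\lambda_2+\lambda_3$.*

*Proof.* The cone is simplicial by Lemma 1(i), and Gorenstein. So it is the ring of invariants of a finite diagonal group $\Gamma\subset SL(3,\mathbb C)$. By Lemma 1(ii), $\Gamma$ is the direct product of the stabilizers $\mu_{d_i}$ of the $T_i$. If $d_1,d_2$ had a common factor, $\mu_{d_1}\mu_{d_2}$ would meet $\mu_{d_3}$ non-trivially. ∎

## 3. An invariant divisor at infinity

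Let $\varphi_1,\dots,\varphi_k\in R$ include $x,y,z$, and put
$$\mu(w)=\sum_{g\in G}\max\big(0,w(g\varphi_1),\dots,w(g\varphi_k)\big).$$

**Proposition 3 (The extremal model).** *There exist a $G$-stable field $K=\mathrm{Frac}(R\cap K)$, algebraically closed in $\mathbb C(X)$, a normal projective $K$-model $F$ of $\mathbb C(X)$ on which $G$ acts, and a geometrically irreducible $G$-stable divisor $S\subset F$, with the following properties. Put $w=-\mathrm{ord}_S$ and $a=a(w)$.*

(i) *The pair $(F,S)$ is plt, $S$ is ample, $F\setminus S=\operatorname{Spec}R_K$, and $-(K_F+S)\sim aS$ with $a>0$.*

(ii) *There are $\kappa>0$, $N\geq1$ and $0\ne h\in R\cap K$ such that $\kappa\mu(w')\ge a(w')+w'(h)/N$ for all divisorial $w'$, with equality for $w$.*

*Proof.* 1. *The minimal model program.* Let $M$ be the product of the linear systems $g\langle1,\varphi_1,\dots,\varphi_k\rangle$, $g\in G$. Take a smooth equivariant compactification $Y_0$ of $X$, with simple normal crossing boundary $D$, on which $M$ is free. After further blow-ups, distinct components of $D$ in the same $G$-orbit are disjoint.

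The divisor $K_{Y_0}+D$ is negative on general lines. We run its equivariant minimal model program [Pr2], first over the image of $M$ and then with scaling of $M$. We obtain a dlt $G$-Mori fibre space $(Y,D_Y)\to B$ and $\kappa>0$ such that $K_Y+D_Y+\kappa M$ is log canonical, nef, and trivial on the fibres. It is semiample by [KMM].

Let $\Theta=\operatorname{div}\omega+D+\kappa M$ on $Y_0$, where $M$ is represented by the section $1$. It is supported on $D$. A non-zero section of some $N\Theta$ is thus a polynomial $h$. For $w'=-v'$, the log canonicity of $(Y_0,D)$ gives
$$\kappa\mu(w')-a(w')\ge v'(\Theta)\ge w'(h)/N.$$
The divisor $N\Theta+\operatorname{div}h$ is zero on the generic fibre $Y_\eta$, and $Y_0\dashrightarrow Y$ is an isomorphism at the generic points of the lc centres of $(Y,D_Y)$. So equality holds for every horizontal lc place of $(Y,D_Y)$.

2. *Reduction to one boundary divisor.* Polynomials are regular on $Y\setminus D_Y$, so $D_Y$ has horizontal components $S_1,\dots,S_n$. The geometric generic fibre is dlt log Fano, hence has a unique minimal lc centre. Therefore the $S_i$ all meet and are geometrically irreducible on $Y_\eta$. By the choice of $Y_0$, each is $G$-stable.

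On $Y_\eta$ we thus have ample Cartier divisors $m_1S_1\sim\dots\sim m_nS_n$. They define a map $Y_\eta\dashrightarrow\mathbb P^{n-1}$. Let $F$ be the generic fibre of the Stein factorization of its normalized graph, and let $K$ be the field of constants of $F$.

Exactly one lc place $S$ of $(Y,D_Y)$ is trivial on $K$, namely the monomial valuation with weights $1/m_i$. It is the only divisor of $F$ not coming from $X$. Hence $(F,S)$ is plt. The divisors $S$ and $-(K_F+S)$ are ample, since $F$ is finite over its image in $Y_\eta\otimes K$.

A prime of $R$ either defines a divisor on $F\setminus S$, or is a unit there and so lies in $K$. This gives $F\setminus S=\operatorname{Spec}R_K$, $K=\mathrm{Frac}(R\cap K)$ and $h\in K$. ∎

Let $\xi=S|_S$, and let $\Delta=\sum(1-1/m_E)E$ be the different on $S$; the $m_E$ are the denominators of $\xi$. By adjunction and Kawamata–Viehweg vanishing (see [Ko]), the pair $(S,\Delta)$ is klt, and
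$$-(K_S+\Delta)\sim a\xi,\qquad \mathrm{gr}_wR_K=\bigoplus_{m\ge0}H^0(S,\lfloor m\xi\rfloor).\tag{2}$$
If $\dim F=3$, this ring is a cone.

For $\varphi$ of degree $m>0$, let $B_\varphi\equiv-(K_S+\Delta)$ be $a/m$ times the zero divisor of $\bar\varphi$. The pluricanonical form $\theta_\varphi=\mathrm{Res}_S(\omega^{m}/\varphi^a)$ has divisor $-m(\Delta+B_\varphi)$ on $S$. For a divisorial valuation $\nu$ of $\mathbb C(S)/\mathbb C$, we put
$$\ell_\varphi(\nu)=1+\nu(\theta_\varphi)/m.$$
If $\nu$ is trivial on $K$, this is its log discrepancy for $(S,\Delta+B_\varphi)$.

An LND $\partial$ of $R$ has a *leading term* $\delta$, which is a homogeneous LND of $\mathrm{gr}_wR$. We write $\deg_\delta$ for the degree along the orbits of $\delta$. We call $\varphi_i$ *dominant* if $w(\varphi_i)$ is maximal.

**Lemma 4.** (i) *There is no $G$-invariant $\nu$ such that $\nu(h)\le0$ and $\ell_{\varphi_i}(\nu)<0$ for all dominant $\varphi_i$.*

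(ii) *The restriction $\nu_\delta$ of $-\deg_\delta$ to $\mathbb C(S)$ satisfies $\nu_\delta(h)\le0$, and $\ell_\varphi(\nu_\delta)<0$ whenever $\delta\bar\varphi=0$.*

(iii) *Either $w$ is monomial in $x,y,z$, or some leading term $\delta$ kills $\bar x,\bar y,\bar z$.*

*Proof.* (i) Take a model on which a divisor meets $S$ transversally along $\nu$, and consider the monomial degree functions $w_\varepsilon=w-\varepsilon\nu$. For small $\varepsilon>0$, the invariance of $\nu$ and the equality $\kappa\mu(w)=a$ give
$$\kappa\mu(w_\varepsilon)-a(w_\varepsilon)=\varepsilon\max_{\varphi_i\text{ dominant}}\ell_{\varphi_i}(\nu).$$
By Proposition 3(ii), this is at least $-\varepsilon\nu(h)/N\geq0$.

(ii) As $\partial$ preserves $\omega$, $\delta$ preserves $\bar\omega$. So $\bar\omega=\Omega\wedge ds$, where $\delta s=1$ and $\Omega$ comes from the quotient. Thus $-\deg_\delta$ has log discrepancy $-1$ for $\bar\omega$, and it vanishes on $\bar\varphi$. Being compatible with the grading, it is a Gauss extension of $\nu_\delta$, and a Gauss extension has the same log discrepancy.

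(iii) The leading term of $\partial/\partial x$ kills $\bar y$ and $\bar z$, and similarly for the other variables. If none of the three kills the remaining form, then $\bar x,\bar y,\bar z$ are algebraically independent. ∎

To prove Theorem 3, we take $\{\varphi_i\}=\{x,y,z\}$. If $\dim F=1$, then $R_K=K[s]$ and $G$ is of type 2. The next two sections treat the other dimensions.

## 4. The case of a fibration into surfaces

**Proposition 5.** *If $\dim F=2$, then $G$ is of type 3.*

*Proof.* The ring $R\cap K$ is algebraically closed in $R$ and has dimension one, so it equals some $\mathbb C[f]$. By Tsen's theorem, $S\cong\mathbb P^1_K$. If $\Delta$ is supported on at most two $K$-points, the ring (2) is toric and Gorenstein, and we are done.

Otherwise $\Delta$ consists of three geometric points or of two conjugate ones, and we seek a contradiction. In these cases $w$ is not monomial. Take $\delta$ as in Lemma 4(iii), and let $\varphi$ be a dominant coordinate.

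The divisor $\Delta+B_\varphi=\sum b_iz_i$ has degree $2$, so the shape of $\Delta$ forces $b_i\le1$ for all $i$. Hence $\nu_\delta$ is not trivial on $K$, and it extends the valuation at $f=\infty$.

Over an algebraic closure of $\mathbb C((1/f))$, such valuations form the tree of discs of the projective line. On the disc $\{\mathrm{ord}(z-z')\ge\rho\}$, the function $\ell_\varphi$, normalized by $\nu(f)=-1$, equals
$$\mathrm{const}+\rho-\textstyle\sum b_i\min(\rho,\mathrm{ord}(z'-z_i)).$$
Its slope in a given direction is therefore $1$ minus the sum of the $b_i$ lying in that direction.

Call *core* the centre of the tripod spanned by the three points of $\Delta$, or the path joining its two points. When we move away from the core, two points of $\Delta$ stay behind, so $\ell_\varphi$ does not decrease. The projection $\nu$ of $\nu_\delta$ to the core thus has $\ell_\varphi(\nu)<0$ for all dominant $\varphi$.

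By Lemma 6 below, the restrictions to $\mathbb C(S)$ of the points of the core form a point or a half-line. A finite group acts trivially on either. This contradicts Lemma 4(i). ∎

**Lemma 6.** *If $\Delta$ consists of two conjugate points, the monodromy around $f=\infty$ exchanges them.*

*Proof.* Over $\bar K$, the ring (2) is given by $UV=Z^d$ with $w(U)=w(V)$ and $d\ge3$. A general fibre of $f$ is thus simply connected. Its link at infinity has $H_1=\mathbb Z/d$, on which a monodromy acts by $-1$ if it exchanges the two points, and trivially otherwise.

Intersect the preimage of a large disc with a much larger ball. The boundary is a homology sphere. It is the union of a bundle of general fibres over the circle and of a piece $W$ lying on the sphere.

If the monodromy at infinity fixes both points, Mayer–Vietoris shows that $\mathbb Z/d$ injects into $H_1(W)$. But $W$ contains the bundle of links over a loop with monodromy $-1$. So $d$ divides $2$, a contradiction. ∎

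## 5. The case of a Fano compactification

Let now $\dim F=3$ and $A=\mathrm{gr}_wR$. We view $(S,\Delta)$ as a smooth orbifold $\mathcal S$, with charts $\mathbb C^2/H_s$ at the points $s\in S$. Its anticanonical class $L$ is ample.

### 5.1. The isotropy groups

**Lemma 7.** *Let $\delta$ be the leading term of an LND. The homogeneous elements of positive degree of $\ker\delta$ have a single common zero $o\in S$, the centre of $\nu_\delta$. The group $H_s$ is abelian for $s\ne o$. If $H_o$ is not abelian, then $\ell_\varphi(\mathrm{ord}_o)<0$ whenever $\delta\bar\varphi=0$.*

*Proof.* The kernel is factorially closed of dimension two, and $\mathrm{Cl}(A)$ is finite. So it contains a pencil without fixed part, which has a base point because $S$ has Picard rank one.

A general orbit of $\delta$ is an affine line. It avoids the base locus, and maps onto a dense part of a component of a member. Hence the base point $o$ is unique. By Lemma 4(ii), it is the centre of $\nu_\delta$.

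Let $s\ne o$, and invert an element of the kernel not vanishing at $s$. The order of vanishing along the ray over $s$ has graded ring $\mathbb C[y_1,y_2,t^{\pm1}]^{H_s}$, and $H_s$ acts freely in codimension one. The leading term of $\delta$ lifts to a bihomogeneous LND of $\mathbb C[y_1,y_2,t^{\pm1}]$ commuting with $H_s$. Its kernel is generated by $t^{\pm1}$ and a linear form. So $H_s$ preserves a line, and is abelian.

Suppose that $H_o$ is not abelian. Its orbits on the exceptional line of the blown-up chart then have at least two points. If $B_\varphi$ had multiplicity at most $2$, its tangent cone would have coefficients at most $1$, and $B_\varphi$ would be log canonical at $o$ by inversion of adjunction. This contradicts Lemma 4(ii). ∎

A point with non-abelian isotropy would be unique, hence fixed by $G$, and $w$ would not be monomial. By Lemma 4(i) and (iii), *all the groups $H_s$ are therefore abelian.*

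### 5.2. Existence of a toric cone

**Proposition 8.** *If all the $H_s$ are abelian, then $A$ degenerates $G$-equivariantly to a toric cone.*

*Proof.* 1. *An anticanonical cycle.* The pencil of Lemma 7, scaled to have class $L$, is not log canonical at $o$. Its log canonical threshold is computed by a plt blow-up. In the chart this is a weighted blow-up [Pr1], with weights $(b_1,b_2)$ in eigencoordinates $y_1,y_2$ of $H_o$. Let $E'$ be its exceptional curve.

As the pencil is mobile, $-(K+E')=L-(b_1+b_2)E'$ is ample. In particular $L^2>4/|H_o|$. By Kodaira vanishing, the section $y_1y_2$ of $-K_{E'}$ extends. We obtain $\Sigma\in|L|$ having an ordinary node in the chart at $o$.

The divisor $\Sigma$ is the polar divisor of a $2$-form without zeros. Its residue along a component through a node is a $1$-form without zeros having a simple pole. So this component is rational and the residue has exactly two poles, both simple.

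By inversion of adjunction, the second pole is again a node of $\Sigma$. Away from the two poles, $\Sigma$ is smooth along the component and has only its generic isotropy. Thus $\Sigma$ is a cycle of rational curves.

2. *The cycle is reducible.* A component $E$ is then a smooth orbifold line with at most two special points. By Kodaira vanishing and duality, $H^1$ vanishes for every line bundle on $\mathcal S$. So
$$\mathrm{gr}_EA=\bigoplus_{m,\,j\ge0}H^0(E,m\xi-jE)$$
is toric, and $j=0$ is a facet. We conclude by Lemma 9 below.

3. *The cycle is irreducible.* Let $\pi:S_1\to S$ be induced by the ordinary blow-up of the chart at $o$, with exceptional curve $E$. The pair $(S_1,\Delta+E)$ is plt. The class $-(K+\Delta+E)$ is that of the strict transform of $\Sigma$, of square $L^2-4/|H_o|>0$. It is therefore nef and big.

The second extremal ray defines a fibration or a birational contraction $S_1\to S_2$. In the latter case the pair remains plt, the contracted curve meets $E$ in one point, and the different on $E$ does not increase. So on both surfaces the different is supported at the points $z_0,z_\infty$ given by the branches of $\Sigma$. We may assume that $z_0$ is not on the contracted curve.

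For $j\geq0$, consider the divisors $D_{m,j}=m\pi^*\xi-jE$ having an integral coefficient along $E$. The corresponding piece of $\mathrm{gr}_EA$ is
$$H^0(\lfloor D_{m,j}\rfloor)/H^0(\lfloor D_{m,j}\rfloor-E).$$
It is zero unless $D_{m,j}$ is pseudo-effective, and it can then be computed on the surface $S_i$ where $D_{m,j}$ is nef. There $\lfloor D_{m,j}\rfloor-E-K$ is the sum of the klt boundary $\Delta-\{D_{m,j}\}$ and of a nef and big divisor. By Kawamata–Viehweg vanishing, the piece is $H^0(E,\lfloor D_{m,j}|_E\rfloor)$.

The coefficients of $D_{m,j}|_E$ are concave piecewise linear functions of $(m,j)$. They are integral away from $z_0,z_\infty$, and linear at $z_0$. Hence the triples $(m,j,\text{order at }z_0)$ are exactly the lattice points of a rational polyhedral cone, and the order at $z_0$ vanishes on a facet.

So Lemma 9 applies to $\mathrm{gr}_EA$. This ends the proof if $G$ fixes $o$.

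4. *The point $o$ is not fixed.* The points with $H_s\not\subset SL(2,\mathbb C)$ form a $G$-stable set, which is empty or equal to $\{o\}$ or to $\Sigma$. As $o$ is the only node of $\Sigma$, this set is empty. So $\Delta=0$, and $S$ is a del Pezzo surface of rank one with singularities of type $A$. We use the list of these surfaces [MZ].

If $o$ is smooth, then $K_S^2>4$. So $S$ is $\mathbb P^2$, $\mathbb P(1,1,2)$, $\mathbb P(1,2,3)$, or the quintic $UV=Z^2-T^3$ in $\mathbb P(1,5,3,2)$. In the first three cases $A$ is toric. In the last it is the coordinate ring or its fifth Veronese subring, and the last paragraph of the proof of Lemma 9 applies.

Suppose that $o$ is of type $A_{n-1}$, $n\geq2$. By step 3, $A$ degenerates, perhaps not equivariantly, to a toric cone. Its class group injects into that of the toric cone, because divisorial sheaves on the total space are Cohen–Macaulay [KM, Corollary 5.25]. So $\mathrm{Cl}(A)$ is cyclic, by Corollary 2.

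By Lemma 1(ii), the ray over $o$ and its translates are then not singular. This means that $\xi$ generates the local class group $\mathbb Z/n$, so $n$ divides $a$. Moreover $a$ divides $K_S^2=a(-K_S\cdot\xi)$. The only surfaces of the list with two points $A_{n-1}$ and $n\mid K_S^2$ are those of type $2A_1+A_3$ and $3A_2$. Both are toric, hence so is $A$. ∎

**Lemma 9.** *Let $A$ be a degeneration with a valuation $\nu$, compatible with the grading, such that $\mathrm{gr}_\nu A$ is a toric cone graded by the exponent of $T_1$. Put $l=d_2d_3$. Then*
$$A=\Big(\mathbb C[U,V,Z,T]\big/\big(UV-(Z^p-\epsilon T^q)^n\big)\Big)^{\mu_l},$$
*where $U,V,Z,T$ have leading forms $T_2^{d_1},T_3^{d_1},T_2T_3,T_1$, and $d_1=np$. Either $\epsilon=0$ and $p=1$, or $\epsilon\neq0$, $\gcd(p,q)=1$ and $l\mid p+q$.*

*Moreover, $A$ has a degeneration to a toric cone with $|\Gamma|=nl\min(p,q)$ which is invariant under all graded automorphisms of $A$.*

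*Proof.* Let $b\in A$ be a homogeneous lift of $T_1^l$, and put $T=b^{1/l}$. The cover $\tilde A=\bigoplus_{j<l}T^{-j}\{\nu\ge j\}$ is étale in codimension one, and its graded ring is $\mathbb C[T_1,T_2,T_3]^{\mu_{d_1}}$.

Lifting generators to $\mu_l$-eigenvectors, we present $\tilde A$ by one homogeneous relation $UV=Z^{d_1}+T(\cdots)$. Successive substitutions $U\mapsto U+T(\cdots)$ and $V\mapsto V+T(\cdots)$ bring it to the form $UV=P(Z,T)$.

As $\mathrm{Cl}(A)$ is finite, $\mu_l$ permutes the irreducible factors of $P$ transitively. Their number divides both $l$ and $d_1$, so it is $1$. This gives the formula. We have $l\mid p+q$ because $ZT$ and $T^q/Z^p$ are $\mu_l$-invariant.

Extracting $n$-th roots of $U$ and $V$, we get $A=\hat A^\Lambda$, where $\hat A$ is given by $UV=Z^p-\epsilon T^q$. The group $\Lambda$ is diagonal of order $nl$ and acts freely in codimension one. Since $\hat A$ is factorial, it is the Cox ring of $A$, and automorphisms lift to it.

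If $p=1$ or $q=1$, then $\hat A$ is a polynomial ring and $A$ is toric. Otherwise let, say, $2\le p<q$. Consider the valuation with weights $(p,p,2,2)$. Its ideals are the $\sum_{pi+2j\ge m}J^i\mathfrak m^j$, where $J$ is the Jacobian ideal and $\mathfrak m$ is the ideal of the origin. So it is invariant, and its graded ring is given by $UV=Z^p$. ∎

If $G$ preserves $\nu$ and acts diagonally on $\mathrm{gr}_\nu A$, all the choices above can be made semi-invariant, for the group of lifts of $G$.

### 5.3. Descent on toric cones

An invariant toric cone is *diagonal* if $G$ multiplies each monomial by a character. We may then assume that the $\lambda_i$ are linearly independent over $\mathbb Q$. A *local slice* of an LND $\partial$ is an element $r$ with $\partial r\ne0$ and $\partial^2r=0$.

**Lemma 10.** *For a diagonal toric cone and $\{i,j,k\}=\{1,2,3\}$, one of the following holds.*

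(a) *There is an LND whose kernel is $G$-stable and contains all elements of degree $<\lambda_i$, and which has a local slice of degree $a(w)$.*

(b) *There is a diagonal toric cone with smaller $|\Gamma|$. Up to an arbitrarily small error, $a$ does not decrease and the elements of degree $<\lambda_i$ keep their degree.*

(c) *There are integers $2\le p<q$ with $p\mid d_i$ and $d_jd_k\mid p+q$, such that $\lambda_i/a<\tau_i:=p/(p+q)$.*

*Proof.* Lift the generators of the semigroup to semi-invariants $b_1,\dots,b_e\in R$. Choosing one monomial in these lifts for each element of the semigroup, we get a basis of $R$. Each generating binomial of the toric ideal, evaluated at the lifts, is a combination of basis elements of smaller degree.

Replace $\lambda_i$ by $\lambda_i+s$. Let $s_0\in(0,\infty]$ be the first value of $s$ at which one of these strict inequalities of degrees fails. Only finitely many values of $s_0$ are possible, and we choose the lifts so that $s_0$ is maximal. For $s<s_0$, the initial ideal of the relations is still the toric ideal.

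Suppose that $s_0=\infty$. Let $R_m$ be spanned by the basis elements whose exponent of $T_i$ is at most $m$. This is a $G$-stable ring filtration. The ring $R_0$ has dimension two, and each $R_m/R_{m-1}$ is torsion-free of rank one over it, as one sees on leading forms. So $R\subset\mathrm{Frac}(R_0)[r]$, where $r$ lifts $T_1T_2T_3$. A multiple of $\partial/\partial r$ gives (a).

Suppose that $s_0<\infty$. The weights at $s_0$ define an invariant degeneration $A'$ satisfying the hypothesis of Lemma 9 for the variable $T_i$.

If $p=1$, replace $Z$ by $Z-\epsilon T^q$. Then $A'$ has semi-invariant generators with the same leading forms which satisfy the toric relations exactly. Their lifts to $R$ give a larger $s_0$, which is impossible. So $p\ge2$.

If $q<p$, Lemma 9 gives (b). If $q>p$, the equality $q(\lambda_i+s_0)=p(\lambda_j+\lambda_k)$ gives (c). ∎

*End of the proof of Theorem 3.* By Proposition 8, there is an invariant toric cone.

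Suppose first that there is a diagonal one. Take it with $|\Gamma|$ minimal, so that (b) never occurs. If (c) held for all three indices, we would have $\tau_1+\tau_2+\tau_3>1$ and, say, $2\le d_1<d_2<d_3$. But $\tau_3<1/2$, and
$$\tau_1+\tau_2\le\frac{d_1^2+d_2^2}{d_1d_2d_3}\le\frac12.$$
The last inequality follows from $d_3\ge d_2+1$ if $d_2\ge4$, and from $d_3\ge5$ if $d_2=3$. So (a) occurs, and $G$ is of type 2.

In general, $G$ lifts to a finite group normalizing $\Gamma$, which acts linearly on suitable $T_i$. If two of the $d_i$ exceed $1$, it is diagonal. If $\Gamma$ is trivial, equivariant lifts of the $T_i$ show that $G$ is of type 1.

There remains $\Gamma=\mu_{d}$ fixing $T_1$, with $\lambda_2=\lambda_3$; for $\lambda_2\ne\lambda_3$ the action is diagonal. Lift $T_1,T_2^d,T_3^d,T_2T_3$ equivariantly to $f,u,u',r$. The relation is $uu'=r^d+\cdots$, and the omitted terms have smaller degree in $u,u',r$. So $G$ is of type 3. ∎

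## 6. Danielewski polynomials

We use the following facts on an LND of $R$ (see [Fr]).

- Its kernel is a factorially closed polynomial ring $\mathbb C[f,u]$, by a theorem of Miyanishi. The Jacobian derivation $\partial=\mathrm{Jac}(f,u,\cdot)$ is an LND with this kernel, and it vanishes on no divisor.
- The map $(f,u):X\to\mathbb C^2$ is surjective [Bo].
- The *plinth ideal* $\partial R\cap\ker\partial$ is principal [DK]. The components of its zero set are *polynomial curves*, that is, they have normalization $\mathbb A^1$ ([Ka], [KaS]).

We call $f$ a *Danielewski polynomial* of degree $d\ge2$ if, for $K=\mathbb C(f)$,
$$R_K=K[u,u',r]/(uu'-P(r)),\qquad\deg P=d.$$
The triple $(u,u',r)$ is a *presentation*. On a surface of this form, over any field of characteristic zero, the kernel of every LND is generated by the first element of some presentation [Da].

We always normalize presentations, using scalings and an affine change of $r$ over $K$. We require that $u,u'\in R$ are divisible by no $f-c$, and that $(K+Kr)\cap R=\mathbb C[f]\oplus\mathbb C[f]r$.

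By the Abhyankar–Moh–Suzuki theorem, $f$ is a coordinate of the kernel $K[u]\cap R$. The curve $u=0$ is a component of the plinth curve, hence polynomial, so this kernel is $\mathbb C[f,u]$. The fibres $X_c=\{f=c\}$ are therefore irreducible, and $u,u',r$ are non-constant on each of them. Thus $P\in\mathbb C[f,r]$ is primitive, and
$$\omega=\frac{df\wedge du\wedge dr}{u\,b(f)}\qquad\text{for some }b\in\mathbb C[f].$$

Let $Y=\{uu'=P(f,r)\}\subset\mathbb C^4$. Comparing volume forms, we see that $X\to Y$ is an isomorphism over $\{b\neq0\}$, and contracts $X_c$ to a curve if $b(c)=0$.

**Lemma 11.** *Let $\mathbb C[f,u]$ be the kernel of an LND, and suppose that $\mathrm{Jac}(f,u,r)=u\,b(f)\neq0$. Then the closure of the image of $\{u=0\}$ in the $(f,r)$-plane is a polynomial curve. In particular, its equation is monic in $r$.*

*Proof.* The image is a curve, since $r$ is constant on the orbits contained in $\{u=0\}$. Let $\tilde C$ be the normalization of its closure.

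For $\varphi\in\mathbb C[f,r]$, the form $\eta=\varphi\,\frac{du}{u}\wedge df$ has a differential which is regular on $X$. So $\eta$ becomes closed after subtracting a regular form. The group $H^2(X\setminus\{ub=0\})$ is spanned by the forms $\frac{du}u\wedge\frac{df}{f-c}$ with $b(c)=0$.

Taking residues along $u=0$, we find constants $\gamma_c$ such that $\varphi\,df-\sum\gamma_c\frac{df}{f-c}$ is exact on an open part of $\tilde C$. By surjectivity, $\tilde C$ has a point over each $c$, so $\gamma_c=0$.

The forms $\varphi\,df$ include all regular forms on $\tilde C$ vanishing to high order at a suitable finite set. They therefore span $H^1(\tilde C)$, which must be zero. ∎

**Proposition 12 (At most one bad fibre).** *Every Danielewski polynomial has a presentation with $\deg b\le1$.*

*Proof.* 1. *A reduction.* It suffices to find an LND killing $f$, a local slice $r$, and a divisorial or toric $w$, non-negative on $R$, such that
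$$w(f)>0,\qquad w(r)=a(w).$$
Indeed, the kernel is then $\mathbb C[f,v]$, where $v$ belongs to a presentation, and the plinth ideal is generated by some $v\,b(f)$. A local slice mapped to this generator gives a presentation with this $b$. Since $v\,b(f)$ divides $\mathrm{Jac}(f,v,r)$, inequality (1) gives $w(b)\le w(f)$.

2. *The choice of $w$.* Apply Proposition 3 to the trivial group and to the polynomials $x,y,z,f^n$. Let $w'$ be the degree along the orbits of an LND killing $f$. It has $a(w')=1$, so $\kappa\ge1/\mu(w')$, a bound independent of $n$. As $a=\kappa\mu(w)\ge\kappa n\,w(f)$, we get $w(f)<a/20$ for large $n$.

If $w$ is monomial in $x,y,z$, we perturb it to positive weights and go to step 4. Otherwise Lemma 4 shows that $f^n$ is dominant, so $w(f)>0$. This excludes $\dim F=1$, where $a=1$.

3. *The case $\dim F=2$.* Denote the base field by $K'$. The zero divisor of $\bar f$ has positive degree less than $(2-\deg\Delta)/20$, and its denominators divide those of $\Delta$. This is impossible if $\Delta$ has three points or two conjugate points.

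So the ring (2) is given by $UV=Z^{d'}$, with $w(Z)=a$ and, say, $w(U)<a/20$. Lifts $u,u',r$ can be chosen to satisfy $uu'=Q(u,r)$, and all elements of degree $<a/20$ lie in $K'[u]$. A multiple of $\partial/\partial r$ is the required LND.

4. *The case $\dim F=3$.* Suppose that $S$ has a point $o$ with non-abelian isotropy. Apply Lemma 7 to the $\delta$ of Lemma 4(iii), and to an LND killing $f$. We get $\ell_\varphi(\mathrm{ord}_o)<0$ for $\varphi=x,y,z,f^n$, contrary to Lemma 4(i).

By Proposition 8, there is thus a toric cone with $w(f)<a/20$. Take one with $|\Gamma|$ minimal. Call $i$ *large* if $\lambda_i\ge a/20$. There are at most two large indices, and the sum of their $\lambda_i$ exceeds $9a/10$.

For a large index, case (b) of Lemma 10 is excluded, and case (a) is what we want. So suppose that (c) holds for each large index. As $\tau_i<1/2$, there are two of them, $i$ and $j$.

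The divisibility conditions show that $1/(\tau_i\tau_j)$ is an integer, necessarily at least $5$. Then $\tau_i+\tau_j<\frac12+2\tau_i\tau_j\le\frac9{10}$, a contradiction. ∎

**Proposition 13.** *Suppose that a presentation has $b=f$. Let $Q(u,r)=0$ be the image of $X_0$ in the $(u,r)$-plane, and let $e=\deg_rQ$. Then $\gcd(d,e)=1$.*

*Proof.* By Lemma 11, applied in both directions, $P$ and $Q$ are monic in $r$. The divisors $\{f=0\}$ and $\{u=0\}$ of $X$ have discrepancy one over $\mathbb C^3_{f,u,r}$. They are therefore the exceptional divisors of the blow-ups of the curves $f=Q=0$ and $u=P=0$.

Let $w$ be the monomial degree function with weights $(1,1,m)$, for $m$ large, and let $S$ be the divisor at infinity of $\mathbb P(1,1,1,m)$. The surface $PQ=0$ contains no lc centre of $S+\{fu=0\}$. For small $\varepsilon$, the boundary
$$S+(1-\varepsilon)\{fu=0\}+\varepsilon\{PQ=0\}$$
thus defines a plt log Fano pair. Our two exceptional divisors have discrepancy at most $0$ for it, so we can extract them crepantly [BCHM].

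An element of $R$ of degree $j$ in $r$ has poles of order at most $j$ along the planes $f=0$ and $u=0$, and has $w\ge(m-2)j$. So the Rees algebra of $w$ is the section ring of $S$ plus the strict transforms of these planes. Its $\operatorname{Proj}$ is a birational contraction of our model. Hence it satisfies Proposition 3(i), and $A=\mathrm{gr}_wR$ is a cone.

We have $A[1/u]=\mathbb C[f,u^{\pm1},r,r^e/f]$ and $A[1/f]=\mathbb C[f^{\pm1},u,r,r^d/u]$. As $\mathrm{Cl}(A)$ is finite, no further divisor lies in $\{fu=0\}$. So $A$ is the intersection of these two rings, a toric cone with $d$ and $e$ among its $d_i$. We conclude by Corollary 2. ∎

**Lemma 14.** *Let $d\ge3$, and let $\varphi$ be a non-constant element of the kernel of an LND of the complex surface $uu'=P(r)$. For the weights $(d,d,2)$, the leading form of $\varphi$ is a multiple of a power of $U$ or of $V$.*

*Proof.* The leading term of the LND lifts to a homogeneous LND of the plane covering $UV=Z^d$. Its kernel is generated by a linear form which is an eigenvector of $\mu_d$, hence by one of the two coordinates. ∎

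**Proposition 15 (Symmetric presentations).** *Let $d\ge3$. Suppose that $\sigma\in Aut(X)$ preserves $\mathbb C[f]$ and $K+Kr$, exchanges $Ku$ and $Ku'$, and preserves the fibre $X_c$. Then $b(c)\ne0$.*

*Proof.* Otherwise $X_c$ is contracted to a $\sigma$-stable curve $C\subset Y_c$. We first record a consequence of the symmetry.

(∗) *Suppose that $C$ is a polynomial curve, and let $\varphi$ be as in Lemma 14, on $Y_c$. Then the degree of $\varphi$ on $C$ is a positive multiple of $d/2$.*

Indeed, let $\alpha>0$ be the degree of $r$ on $C$. By symmetry, $u$ and $u'$ both have degree $d\alpha/2$, and Lemma 14 applies.

Let $(v,v',s)$ be a presentation given by Proposition 12, with polynomial $b^*$ and hypersurface $Y^*$. We work near $f=c$.

1. *One of $v,v'$ has a pole along $Y_c$.* Say $v=\varphi/(f-c)^n$, with $n>0$ and $\varphi|_{Y_c}\ne0$. As $v$ is regular on $X$, the function $\varphi$ vanishes on $C$. After multiplication by a suitable power of $f-c$, the LND killing $f$ and $v$ induces an LND of $Y_c$, which kills $\varphi$.

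So $C$ is a component of a fibre of the quotient map. By [Da] it is an affine line, which contradicts (∗).

2. *Both are regular along $Y_c$.* Then so is $s$, which is integral over $\mathbb C[f,v,v']$. We get a birational morphism $Y\to Y^*$ with Jacobian $b^*/b$. Hence $b^*$ is a constant multiple of $f-c$, and this morphism is an isomorphism near $f=c$.

By Lemma 11, the projections of $C$ to the $(v,s)$-plane and to the $(v',s)$-plane are polynomial curves. Both projections are birational and $s$ is not constant, so $C$ is polynomial.

The degree of $v$ on $C$ is prime to $d$ by Proposition 13. This contradicts (∗). ∎

## 7. Conjugation in the group $Bir(\mathbb C^3)$

We say that $G$ is *birationally linear* if it is conjugate in $Bir(X)$ to a subgroup of $GL(3,\mathbb C)$.

### 7.1. Fibrations into lines and planes

**Proposition 16.** *A group of type 2 is birationally linear.*

*Proof.* Finite groups acting on the plane are linearizable, so $G$ acts linearly on suitable generators $f,u$ of the kernel. It multiplies $\partial=\mathrm{Jac}(f,u,\cdot)$ by a character. Averaging over the affine space of rational solutions of $\partial s=1$, we find a semi-invariant one. Then $\mathbb C(X)=\mathbb C(f,u,s)$. ∎

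From now on $G$ is of type 3. Let $G_0$ be the subgroup fixing $f$. The quotient $G/G_0$ is cyclic, and acts linearly on a translate of $f$.

**Lemma 17.** *If $\mathbb C(X)=K(v_1,v_2)$ and $W=Kv_1+Kv_2$ is $G$-stable, then $G$ is birationally linear.*

*Proof.* The character of $G_0$ on $W$ is $G$-invariant. As $G/G_0$ is cyclic, it extends to the character of a complex representation $W_0$ of $G$. By Hilbert's Theorem 90, the space $\mathrm{Hom}_{G_0}(W_0\otimes K,W)$ is spanned by its $G$-invariants. A general invariant is an isomorphism. ∎

This settles the case $d=1$. For $d\ge2$, we lift a minimal system of generators of the graded ring equivariantly.

If $w(U)<w(V)$, the relation is linear in the generator $u'$ of highest degree. Its coefficient $u$ has leading form $U$ and spans a $G$-stable line. The relation reads $uu'=Q(u,r)$, so $G$ is of type 2.

We may therefore assume that $w(U)=w(V)$.

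### 7.2. The case $d\ge3$

Completing the product $uu'$, we obtain a presentation such that $G$ preserves $K+Kr$ and the pair $\{Ku,Ku'\}$. We may assume that some element exchanges these two lines, since otherwise $G$ is of type 2.

Call $c$ *good* if some presentation has $b(c)\ne0$. By Proposition 12, at most one value is not good. That value would be fixed by $G$, so Proposition 15 shows that all values are good.

Let $r_1,\dots,r_d$ be the roots of $P$, with mean $r_0$. Put $\rho=(r-r_0)/b$ and write $P=b^d\,\Pi(f,\rho)$, with $\Pi$ monic in $\rho$.

The second homology of a general fibre of $f$ is the root lattice $A_{d-1}$. The periods of $\omega/df$ on its roots are the numbers $2\pi i(r_j-r_k)/b$. The automorphism group of this lattice is $\pm\mathfrak S_d$, so $\Pi$ does not depend on the presentation, up to the sign of $\rho$.

As all values are good, $\Pi$ is a polynomial and the curve $\Pi=0$ is smooth. By Lemma 11 it is an affine line, so $\Pi$ is a coordinate of $\mathbb C[f,\rho]$. The group $G$ acts on this ring and multiplies $\Pi$ by a character. Averaging as in Proposition 16, we get $\mathbb C[f,\rho]=\mathbb C[\Pi,t]$ with $t$ semi-invariant.

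By Proposition 15, no element exchanging $Ku$ and $Ku'$ fixes a root of $b$. So we can write $b=b_1b_2$, where $G$ permutes the lines $\mathbb Cb_1,\mathbb Cb_2$ as it permutes $\mathbb Cu,\mathbb Cu'$. Consider the functions
$$u/b_1^d,\qquad u'/b_2^d,\qquad t.$$
The product of the first two is $\Pi$, so the three generate $\mathbb C(X)$. The group $G$ acts linearly on them.

### 7.3. The case $d=2$

Completing the squares, we write the generic fibre as a smooth quadric $\{\Phi=\gamma\}$ in a three-dimensional $K$-space $W$. Here $\Phi$ is a quadratic form, and $G$ acts semilinearly on $W$. In particular $G_0\subset O(\Phi)$.

The conic at infinity has a $K$-point, so $f$ is a Danielewski polynomial. By Lemma 11, after a translation of $f$, the discriminant of the projective quadric is $f$ modulo squares. In particular $f$ is semi-invariant. We make three observations.

(α) *If $G$ fixes a $K$-point of the projective quadric, it is birationally linear.* Indeed, the projection from this point gives a plane with an invariant line, and Lemma 17 applies.

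(β) *If $G$ preserves a pair of $K$-points of the conic, it is birationally linear.* Indeed, we get a presentation $uu'=r^2-f\,q(f)^2$, and $G$ acts linearly on $u/q$, $u'/q$, $r/q$.

(γ) *An involution $\iota\in G_0\cap SO(\Phi)$ fixes two $K$-points of the conic.*

To prove (γ), note that by Smith theory the fixed locus of $\iota$ in $X$ is an affine line. The function $f$ has degree two on it, with one critical value $c_1$.

If $c$ is good, then $X_c$ is singular exactly when $c=0$, and its singular point is then fixed by $\iota$. A fixed point is critical for $f$ if and only if it is critical for the restriction of $f$ to the fixed locus. Hence a good value equals $0$ if and only if it equals $c_1$.

At most one value is not good, so $c_1=0$. The fixed points of $\iota$ on the generic fibre are thus defined over $K(\sqrt f)$. Comparing discriminants, we see that the plane orthogonal to the axis of $\iota$ is hyperbolic. This proves (γ).

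We conclude according to the image $\bar G_0$ of $G_0$ in the automorphism group of the conic.

- If $\bar G_0$ is trivial, the conic descends to $K^G$. Tsen's theorem gives a fixed point, and (α) applies.
- If $G_0$ is generated by a reflection, the same argument applies to its conic of fixed points.
- If $\bar G_0$ is cyclic of order at least $3$, or dihedral of order at least $6$, its main axis gives a $G$-stable pair of points. They are eigenlines for distinct constant eigenvalues, so they are defined over $K$. Then (β) applies.
- If $G_0\cap SO(\Phi)$ has order two, then (γ) and (β) apply.
- In the remaining cases, $H=G_0\cap SO(\Phi)$ is $(\mathbb Z/2)^2$, $\mathfrak A_4$, $\mathfrak S_4$ or $\mathfrak A_5$. There are coordinates on $W$ in which $H$ acts by constant matrices and $\Phi$ is proportional to $\sum x_i^2$. This follows from (γ) for the first group, and from irreducibility for the others. By the value of the discriminant, we can rescale so that the quadric is $\sum x_i^2=f$. The matrices of $G$ then have constant multipliers and normalize $H$. As the normalizer of $H$ in the orthogonal group is finite, they are constant. So $G$ is linear in $x_1,x_2,x_3$.

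### 7.4. Proofs of Theorems 1 and 2

The first assertion of Theorem 1 follows from Theorem 3 and Sections 7.1 to 7.3. For a linear group $G$, the quotient $\mathbb C^3/G$ is birational to $(\mathbb P^2/G)\times\mathbb P^1$. It is rational by Castelnuovo's theorem.

For Theorem 2, let $g$ be locally finite. If $g$ has finite order, we apply Theorem 1. If it is semisimple of infinite order, it lies in an infinite diagonalizable group, and we apply [KR].

Otherwise $g=g_s\exp\partial$, where $g_s$ is semisimple and commutes with the LND $\partial$. The kernel of $\partial$ is generated by two eigenvectors $f,u$ of $g_s$. Choose a local slice $r$ which is also an eigenvector. In the birational coordinates $(r/\partial r,f,u)$, the map $g$ is almost-diagonal.

Finally, two diagonal maps of the same finite order are conjugate in $Bir(X)$, by [Bl]. ∎
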